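\documentclass[a4paper,11pt]{amsart}
\usepackage{mathtools,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Op}{Op}

\title[Travel time tomography with partial data]{H\"older stability of travel time tomography with partial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If a smooth conformal deformation of a real analytic simple metric in dimension $n\geq3$ changes the travel times from a small open set of boundary sources by at most~$\eps$, then, under a priori bounds, the deformation is $O(\eps^\theta)$ in the whole manifold. The linearized problem admits no such estimate: we control the singularities that are invisible to the X-ray transform through the quadratic term of the eikonal equation. For the Euclidean metric we obtain the optimal exponent~$1/2$. For a generic smooth reference metric no H\"older estimate holds.
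\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g_0)$ be a simple Riemannian manifold of dimension $n\geq3$. This means that $M$ is a compact ball with strictly convex boundary and that any two points are joined by a unique geodesic which depends smoothly on them. For a smooth function $q>-1$ we denote by~$d_q$ the distance function of the metric $(1+q)g_0$. Travel time tomography asks for~$q$, given the distances between boundary points. Its linearization at $q=0$ is, up to a factor, the X-ray transform
\begin{equation}
Iq(\ell)=\int_\ell q,
\end{equation}
where $\ell$ is a geodesic of~$g_0$.

Suppose that the data are available only for an open set~$\Omega$ of geodesics, such as those starting in a small set $\Gamma\subset\partial M$ or those meeting a small set $V\subset M$. For the Euclidean X-ray transform Ilmavirta and M\"onkk\"onen proved uniqueness with data of the second type, for functions that vanish in~$V$ \cite{IM1} and for one-forms that are closed in~$V$ \cite{IM2}. Such linear problems are severely unstable. A covector is called invisible if it is not conormal to any geodesic in~$\Omega$, and a function oscillating rapidly in an invisible direction has negligible integrals. Does the nonlinear problem inherit this instability? If $|d_q-d_0|\leq\eps$ on~$\Omega$, can $q$ be larger than every power of~$\eps$?

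We prove that it cannot when $g_0$ is real analytic. The reason is the following. Let $\ell$ join $x$ to~$x'$ and put $u=d_q(x,\cdot)-d_0(x,\cdot)$. The eikonal equation gives
\begin{equation}\label{eq:basic}
2u(x')=Iq(\ell)-\int_\ell|\nabla u|^2 .
\end{equation}
An invisible oscillation does not contribute to the first term, but it contributes the square of its amplitude to the second. We integrate~\eqref{eq:basic} against a weight on~$\Omega$ which changes sign. The weight annihilates the first term up to an exponentially small error, and yet the second term remains positive on invisible oscillations.

The results are stated in section~\ref{sec:main} and compared with earlier work in section~\ref{sec:related}. Section~\ref{sec:prel} collects the tools and section~\ref{sec:proofs} contains the proofs.

\subsection{Main results}\label{sec:main}

We call $(M,g_0)$ analytic if $M$ is a smooth domain in an open real analytic Riemannian manifold. Let $\G$ be the manifold of oriented maximal geodesics of~$g_0$. We regard them as closed segments and identify them with pairs of distinct boundary points. For $\Omega\subset\G$ we write
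\[
\eps_\Omega(q)=\sup_{(x,x')\in\Omega}|d_q(x,x')-d_0(x,x')|,
\]
and we write $\eps_\Gamma$ when $\Omega$ consists of the geodesics starting in $\Gamma\subset\partial M$. An \emph{a priori class} is a compact set $\F\subset C^\infty(M)$ such that $(1+q)g_0$ is a simple metric for every $q\in\F$.

\begin{theorem}\label{thm:main}
Let $(M,g_0)$ be an analytic simple manifold of dimension $n\geq3$ and let $\Gamma\subset\partial M$ be a nonempty open set. There is $\theta>0$ such that for every a priori class~$\F$ there is $C>0$ with
\[
\|q\|_{C^1(M)}\leq C\,\eps_\Gamma(q)^\theta\qquad\text{for all }q\in\F.
\]
\end{theorem}

The function~$q$ is not assumed to be analytic, to be small, or to vanish near the boundary, and no convex foliation is needed. In particular $\eps_\Gamma(q)=0$ implies $q=0$. A similar estimate holds for general open sets of geodesics.

\begin{theorem}\label{thm:general}
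Let $(M,g_0)$ be as in theorem~\ref{thm:main}, let $K_0\subset M$ be compact, and let $\Omega\subset\G$ be open and connected. Assume that the geodesics in~$\Omega$ cover~$K_0$ and that one of them misses~$K_0$. There is $\theta>0$ such that $\|q\|_{C^1(M)}\leq C\eps_\Omega(q)^\theta$ on every a priori class of functions supported in~$K_0$, with $C$ depending on the class.
\end{theorem}

This covers the data set of \cite{IM1,IM2}, unless the unknown region blocks every geodesic through~$V$.

\begin{corollary}\label{cor:V}
Let $(M,g_0)$ be as above and let $\Omega$ consist of the geodesics meeting an open set $V\subset M$. If one of them misses the compact set~$K_0$, then the conclusion of theorem~\ref{thm:general} holds.
\end{corollary}

In the Euclidean case we can identify the exponent.

\begin{theorem}\label{thm:euclid}
Let $M\subset\R^n$, $n\geq3$, be a compact smooth strictly convex domain with the Euclidean metric, and let $\Gamma\subset\partial M$ be nonempty and open. Let $\F$ be an a priori class of functions supported in a compact subset~$K_0$ of the interior of~$M$. Then
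\[
\|q\|_{L^2(M)}\leq C\,\eps_\Gamma(q)^{1/2}\qquad\text{for all }q\in\F.
\]
\end{theorem}

Our last theorem shows that these estimates fail for the linearized problem, that the exponent $1/2$ is optimal, and that analyticity of the reference metric cannot be replaced by smoothness. Its hypothesis holds whenever $\Gamma$ is small enough.

\begin{theorem}\label{thm:sharp}
Let $(M,g_0)$ be a smooth simple manifold and $\Gamma\subset\partial M$ a nonempty open set. Assume that some covector at an interior point is not conormal to any geodesic starting in~$\overline\Gamma$.
\begin{enumerate}
\item[(a)] There are nonzero functions $q_j\to0$ in $C^\infty(M)$, supported in a fixed compact subset of the interior, such that $\eps_\Gamma(q_j)\leq C\|q_j\|_{L^2}^2$ and $|Iq_j|\leq\|q_j\|_{L^2}^j$ on all geodesics starting in~$\Gamma$.
\item[(b)] For $f$ in a residual subset of a neighborhood of $0$ in $C^\infty(M)$ the following holds with $e^fg_0$ as the reference metric: there are $q_j\to0$ in $C^\infty(M)$ with $\eps_\Gamma(q_j)<\|q_j\|_{L^2}^j$.
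\end{enumerate}
\end{theorem}

\begin{remark}
We do not treat surfaces, deformations that are not conformal, or the case where every geodesic through~$V$ meets the support of~$q$. We do not know the best exponent in theorem~\ref{thm:main} for a general analytic metric.
\end{remark}

\subsection{Related results}\label{sec:related}

With full data a simple metric is determined within its conformal class by the work of Mukhometov and Romanov~\cite{MR}. Stefanov and Uhlmann~\cite{SU09} proved local lens rigidity with incomplete data near generic metrics, including analytic ones, assuming that no covector is invisible. The closest earlier result is due to Stefanov, Uhlmann and Vasy~\cite{SUV}. They recover a smooth conformal factor near~$\Gamma$, with H\"older stability, from the distances on $\Gamma\times\Gamma$, and they recover it globally from full data under a foliation condition. In their setting too every covector of the recovered region is visible. We use their local theorem to start the proof of theorem~\ref{thm:main}. A semi-discrete version of the travel time problem is studied in~\cite{Kl}. To our knowledge the estimates above are the first H\"older estimates for travel time tomography in an infinite-dimensional class of smooth unknowns when there are invisible covectors.

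For the linear problem, uniqueness from a small set of sources goes back to~\cite{HSSW} in Euclidean space. Support theorems in analytic geometries were proved in \cite{BQ,Kr,MST,SU08} by microlocal versions of Holmgren's theorem, and we borrow from them the idea of moving a geodesic until it touches the support. Invisible singularities and the instability they cause are discussed in~\cite{KRS,Q}.

The exponential weights and the anisotropic rescaling in section~\ref{sec:positivity} come from the work of Uhlmann and Vasy~\cite{UV} and Vasy~\cite{V} on the normal operator. The inversion of analytic symbols in section~\ref{sec:weights} follows Boutet de Monvel and Kr\'ee~\cite{BK} and Sj\"ostrand~\cite{Sj}. The new ingredients are the weights that annihilate the linear term in~\eqref{eq:basic} and the positivity of the quadratic term against them.

\section{Preliminaries}\label{sec:prel}

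Gradients, norms and the arc length~$\tau$ refer to~$g_0$. Geodesics are continued slightly beyond~$\partial M$ when needed. The positive constants $c$ and~$C$ may change from line to line.

\subsection{The eikonal equation}

We call a family $\F\subset C^\infty(M)$ \emph{uniform} if the metrics $(1+q)g_0$ are simple, the functions~$q$ are bounded in $C^2(M)$, and the functions~$d_q$ are bounded in~$C^2$ on compact subsets of $M\times M$ away from the diagonal. A single simple metric gives a uniform family. So does $\{q:\|q\|_{C^k}\leq\eta\}$ for $k\geq4$ and small~$\eta$, because the geodesic flow depends continuously on the metric.

For $x\in\partial M$ put
\[
u=d_q(x,\cdot)-d_0(x,\cdot),\qquad w=\nabla u,\qquad X=\nabla d_0(x,\cdot).
\]
On a geodesic $\ell=(x,x')$ we always use the functions belonging to its initial point~$x$, so that $X=\partial_\tau$ on~$\ell$. Subtracting the two eikonal equations gives
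\begin{equation}\label{eq:eik}
2Xu+|w|^2=q .
\end{equation}
We write vectors in an orthonormal frame $(e_i)$. Differentiating~\eqref{eq:eik} gives $Xw_i=\frac12e_iq+[X,e_i]u-\sum_jw_je_iw_j$. Hence for a uniform family there is~$L$ such that, at a fixed positive distance from~$x$,
\begin{equation}\label{eq:transport}
|Xw-\tfrac12\nabla q|\leq L|w|,\qquad |q|\leq L|w|,\qquad |w|+|Xw|\leq L .
\end{equation}
Notice that the nonlinear term is absorbed into $L|w|$ with no loss of derivatives.

Let $\nu$ be the outer unit normal and $w^T$ the tangential part of~$w$ at~$x'$. If $\ell$ stays in a compact subset of~$\G$, then $\ip X\nu\geq c$ and $\ip{X+w}{\nu}\geq0$ at~$x'$. Solving~\eqref{eq:eik} for $\ip w\nu$ gives at~$x'$
\begin{equation}\label{eq:bdry}
|w|\leq C(|q|+|w^T|),\qquad \Big|w-\frac{q\,\nu}{2\ip X\nu}\Big|\leq C(|w^T|+|w|^2).
\end{equation}

We use two standard interpolation facts for functions bounded in~$C^2$. A bound $O(\eps)$ in $L^\infty$ gives a bound $O(\eps^{1/2})$ for the gradient. A bound $O(\eps)$ in~$L^2$ gives a bound by a positive power of~$\eps$ in~$C^1$. In particular $|w^T(x')|\leq C\eps_\Omega(q)^{1/2}$ on compact subsets of~$\Omega$.

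We also need the following local result, stated in the form we use.

\begin{lemma}[{\cite[Theorems 1.1 and 1.4]{SUV}}]\label{lem:SUV}
Let $n\geq3$, let $\Gamma\subset\partial M$ be open and $x_0\in\Gamma$. If $(1+q)g_0$ is simple and $\eps_\Gamma(q)=0$, then $q=0$ near~$x_0$. Moreover, there are $k,\eta,\theta,C>0$ and a neighborhood~$B$ of~$x_0$ in~$M$ such that $\|q\|_{C^2(B)}\leq C\eps_\Gamma(q)^\theta$ whenever $\|q\|_{C^k(M)}\leq\eta$.
\end{lemma}

\subsection{An identity on the line}

For a compactly supported scalar or vector-valued measure~$F$ on~$\R$ put
\[
\mathcal P(F)=-\frac12\iint|\tau-\tau'|\,dF(\tau)\cdot dF(\tau').
\]
We write $\|\cdot\|$ for the $L^2$ norm on the line and $\|\cdot\|_1$ for the total variation of a measure.

\begin{lemma}\label{lem:line}
Let $v$ be of bounded variation with $v'=F+G$, where $v$, $F$ and~$G$ are supported in an interval of length~$l$. Then for $0<\eta\leq1$
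\[
\big|\mathcal P(F)-\|v\|^2\big|\leq\eta\|v\|^2+\eta^{-1}l\|G\|_1^2,\qquad \Big|\int dF\Big|\leq\|G\|_1 .
\]
\end{lemma}

\begin{proof}
Two integrations by parts give $\mathcal P(v')=\|v\|^2$. In $\mathcal P(v'-G)$ one integration by parts bounds the cross terms by $\|v\|_{L^1}\|G\|_1\leq l^{1/2}\|v\|\|G\|_1$, and $|\mathcal P(G)|\leq\frac l2\|G\|_1^2$. The second claim follows from $\int v'=0$.
\end{proof}

\subsection{Geodesics touching a compact set}

\begin{lemma}\label{lem:touch}
Let $(M,g_0)$ be analytic and simple, $K\subset M$ compact, and $\Omega\subset\G$ open and connected. Suppose that some but not all geodesics in~$\Omega$ meet~$K$. Then some $\gamma\in\Omega$ meets~$K$ at exactly one point~$z_0$, and there is an analytic function~$\zeta$ near~$z_0$ such that
\begin{enumerate}
\item[(i)] $\zeta(z_0)=0$, $d\zeta(z_0)\neq0$, and $\zeta>0$ on $K\setminus\{z_0\}$ near~$z_0$;
\item[(ii)] $\zeta\circ\gamma$ has a nondegenerate local maximum at~$z_0$.
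\end{enumerate}
\end{lemma}

\begin{proof}
The geodesics missing~$K$ form a nonempty proper open subset of~$\Omega$. By connectedness this subset contains a coordinate ball whose boundary contains a geodesic $\gamma\in\Omega$ meeting~$K$. Let $\varphi$ be a defining function of the ball. Then $\varphi(\gamma)=0$, $d\varphi(\gamma)\neq0$, and $\varphi\geq0$ on the nearby geodesics that meet~$K$.

The space $T_\gamma\G$ consists of the normal Jacobi fields~$Y$. The Wronskian is nondegenerate, so $d\varphi(Y)=\ip{Y'}{J}-\ip{Y}{J'}$ for some normal Jacobi field $J\neq0$. If $\gamma(\tau)\in K$, then $\gamma$ minimizes~$\varphi$ among the nearby geodesics through~$\gamma(\tau)$, and hence $J(\tau)=0$. There are no conjugate points, so this happens at exactly one point $z_0=\gamma(\tau_0)$, and $J'(\tau_0)\neq0$.

Choose near~$z_0$ a smooth vector field that equals $\dot\gamma-\eta J$ along~$\gamma$, with $\eta>0$ small. Let $\zeta_0(z)$ be the value of~$\varphi$ at the geodesic through~$z$ tangent to this field. Then $\zeta_0\geq0$ on~$K$, $\nabla\zeta_0(z_0)=-J'(\tau_0)$, and
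\[
\zeta_0(\gamma(\tau))=-\eta|J(\tau)|^2+O(\eta^2|J(\tau)|^2).
\]
In analytic coordinates centered at~$z_0$, let $\zeta$ be the second order Taylor polynomial of~$\zeta_0$ plus a small positive multiple of~$|z|^2$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

In sections \ref{sec:weights}--\ref{sec:local} we work near a geodesic~$\gamma$ with $z_0$ and~$\zeta$ as in lemma~\ref{lem:touch}. Complete~$\zeta$ to analytic coordinates $z=(t,y,\zeta)$ centered at~$z_0$, where $y\in\R^{n-2}$. We choose them so that at~$z_0$ we have $\partial_t=\dot\gamma$ and the vectors $\partial_t,\partial_{y_1},\dots,\partial_{y_{n-2}}$ are orthonormal.

Fix a small geodesic ball~$U_0$ centered at~$z_0$. The geodesics~$\ell$ near~$\gamma$ cross~$U_0$ as graphs $\ell(t)=(t,y(t),\zeta(t))$ with $\zeta''\leq-c$. We use $(y(0),\zeta(0),y'(0),\zeta'(0))$ as analytic coordinates for~$\ell$ and denote their Lebesgue measure by~$d\ell$. Put
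\[
s(\ell)=y'(0)\in\R^{n-2},\qquad \Phi(\ell)=\max_t\zeta(t).
\]
The function~$\Phi$ is analytic. Let $\ell(z,s,\sigma)$ be the geodesic through~$z$ which has the given value of~$s$ and satisfies $\zeta'=\sigma$ at~$z$. Then $d\ell\,d\tau=\J(z,s,\sigma)\,dz\,ds\,d\sigma$ with $\J$ positive and analytic.

\subsection{Weights with prescribed backprojection}\label{sec:weights}

This is the only step that uses analyticity.

\begin{lemma}\label{lem:weight}
For small $h>0$ there are real functions $b_h$ near~$\gamma$, with $b_h=b_0+O(h)$ in~$C^\infty$ and $b_0>0$, that have the following property. If $\vartheta\in C_c^\infty(\G)$ has small enough support and equals~$1$ near~$\gamma$, then uniformly for $(z,s)$ near~$0$
\begin{equation}\label{eq:weight}
h^{-1/2}\int(\vartheta b_he^{-\Phi/h})(\ell(z,s,\sigma))\,\J\,d\sigma=e^{-\zeta/h}\big(1+O(e^{-c/h})\big).
\end{equation}
\end{lemma}

\begin{proof}
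We first solve the problem in formal power series in~$h$. All functions are extended holomorphically to small complex neighborhoods. The function $\Phi-\zeta$ has the nondegenerate minimum~$0$, both as a function of~$\sigma$ at fixed $(z,s)$ and as a function of~$t$ at fixed~$\ell$. In either case it is the square of an analytic coordinate. We use the expansion
\begin{equation}\label{eq:laplace}
h^{-1/2}\int e^{-r^2/h}H(r)\,dr\sim\sqrt\pi\sum_j\frac{h^j}{4^jj!}H^{(2j)}(0),
\end{equation}
and the same with $-h$ in place of~$h$. It turns the integrals
\begin{align*}
\mathcal Ab(z,s)&=h^{-1/2}\int e^{-(\Phi-\zeta)/h}\,b(\ell(z,s,\sigma))\,\J\,d\sigma,\\
\mathcal Bf(\ell)&=(-h)^{-1/2}\int e^{(\Phi-\zeta(t))/h}f(\ell(t),s(\ell))\,dt
\end{align*}
into formal series $\sum h^j\mathcal A_j$ and $\sum h^j\mathcal B_j$. By Cauchy's estimates $\mathcal A_j$ and~$\mathcal B_j$ have norm at most $C^{j+1}j!$ from bounded holomorphic functions on a fixed neighborhood to those on a smaller one.

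For $h=i/k$ with $k\to\infty$ both series are ordinary stationary phase expansions. We may therefore compute their product by inserting cutoffs and using Fubini's theorem. Let $\rho$ and $\rho e$ be the increments of $t$ and~$\zeta$ from~$z$ to the point $\tilde z=\ell(t)$. The total phase is $k\rho e$, and $(\rho,e)$ can be taken as the variables of integration. Thus $\mathcal{AB}=\sum h^j\mathcal C_j$ with
\[
\mathcal C_jf(z,s)=\frac{2\pi}{j!}(\partial_\rho\partial_e)^j\big[\J_1\,f(\tilde z,s)\big]_{\rho=e=0},
\]
where $\J_1$ is positive and analytic and $\tilde z=z+O(\rho)$. In particular $\mathcal C_0$ is multiplication by a positive function.

Let $|\cdot|_r$ be the supremum norm on the polydisc of radius~$r$, and let $r_0/2\leq r'<r\leq r_0$ with $r_0$ small. Cauchy's estimate on $|\rho|\leq c(r-r')$, $|e|\leq c$ gives
\[
|\mathcal C_0^{-1}\mathcal C_jf|_{r'}\leq\Big(\frac{Cj}{r-r'}\Big)^j|f|_r,\qquad j\geq1 .
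\]
The formal solution of $\mathcal{AB}f=1$ is $f=\sum h^jf_j$, where $f_j$ is a signed sum of at most $2^j$ terms
\[
\mathcal C_0^{-1}\mathcal C_{j_1}\cdots\mathcal C_0^{-1}\mathcal C_{j_m}\mathcal C_0^{-1}1,\qquad j_1+\dots+j_m=j,\quad j_i\geq1.
\]
Letting the $i$th factor reduce the radius by $j_ir_0/(2j)$ we get $|f_j|_{r_0/2}\leq C^{j+1}j^j$. Hence $b=\mathcal Bf=\sum h^jb^{(j)}$ solves $\mathcal Ab=1$, and $|b^{(j)}|\leq C^{j+1}j!$ on a fixed complex neighborhood of~$\gamma$. The coefficients are real on the real domain, and $b_0:=b^{(0)}$ is positive.

Put $b_h=\sum_{j<m}h^jb^{(j)}$ with $m=\lfloor c_1/h\rfloor$ and $c_1$ small. Then $b_h=b_0+O(h)$ on the complex neighborhood. If the integral in~\eqref{eq:laplace} is taken over a small fixed interval and $H$ is holomorphic, Taylor's formula bounds the remainder after $i$ terms by $C^{i+1}i!\,h^i\sup|H|$. Expanding the contribution of~$b^{(j)}$ to $m-j$ terms we find
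\[
\mathcal Ab_h=1+O(C^{m+1}m!\,h^m)=1+O(e^{-c/h}).
\]
For $(z,s)$ near~$0$ the cutoff~$\vartheta$ changes the integrand only where $|\sigma|\geq c$, which gives another error $O(e^{-c/h})$.
\end{proof}

Fix such a cutoff $\vartheta\geq0$. Choose $\chi_0,\chi\in C_c^\infty(\R^{n-2})$ with
\[
\chi_0\geq0,\quad\chi_0\not\equiv0,\quad\lambda:=\Delta\chi_0,\quad\chi\geq|\lambda|,\quad\chi>0\text{ on }\spt\chi_0 .
\]
This is where we need $n\geq3$. We take the supports so small that on them $|s|<1/2$, \eqref{eq:weight} holds, and $\vartheta(\ell(0,s,0))=1$. Define
\[
W_\lambda(\ell)=h^{-1/2}\lambda(s)\,\vartheta\,b_h\,e^{-\Phi/h},
\]
and define $W_\chi$ in the same way. Then $|W_\lambda|\leq W_\chi$. For bounded $f$ supported near~$z_0$, lemma~\ref{lem:weight} and $\int\lambda=0$ give
\begin{equation}\label{eq:annihilate}
\Big|\int W_\lambda\,If\,d\ell\Big|\leq Ce^{-c/h}\int|f|e^{-\zeta/h}dz,\qquad
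\int W_\chi\,I|f|\,d\ell\geq c\int|f|e^{-\zeta/h}dz .
\end{equation}

\subsection{Positivity of the quadratic term}\label{sec:positivity}

For a real function~$F$ supported near~$z_0$ put
\[
P_\lambda(F)=\int W_\lambda\,\mathcal P(F|_\ell\,d\tau)\,d\ell,\qquad N(F)=\int W_\chi|IF|^2d\ell,
\]
and define $P_\chi$ like~$P_\lambda$.

\begin{lemma}\label{lem:pos}
There are a neighborhood~$U_1$ of~$z_0$ and $C_0,C_1>0$ such that for all $F\in C_c^\infty(U_1)$ and all small~$h$
\[
P_\chi(F)\leq C_0P_\lambda(F)+C_1h^{1/2}N(F).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Rescaling.} Put $\hbar=h^{1/2}$ and $F=e^{\zeta/2h}F^\sharp$. We treat $P_\lambda$ and~$P_\chi$ (with $j=1$) together with $\hbar N$ (with $j=0$). Write two points of a geodesic as $z$ and $\tilde z=z+\rho(1,a,e)$. Then $(z,a,e,\rho)$ are coordinates for the triples $(\ell,\tau,\tau')$, and $(a,e)=(s,\sigma)$ when $z=0$ and $\rho=0$. Each of the three forms equals
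\[
\hbar^{-j}\int F^\sharp(z)F^\sharp(\tilde z)\,|\rho|^jA_h(z,a,e,\rho)\,e^{-\Theta/h}\,d\rho\,da\,de\,dz,
\]
where $\Theta=\Phi-\frac12(\zeta(z)+\zeta(\tilde z))$. After a harmless cutoff the amplitude is smooth and compactly supported, and $A_h=A_0+O(h)$ in~$C^\infty$. The function~$\Theta$ vanishes at $e=\rho=0$, and the concavity of~$\zeta$ along geodesics gives $\Theta\geq c(e^2+\rho^2)$.

Substitute $e=\hbar E$ and $\rho=\hbar T$, and write $F^\sharp(z)=f(Z)$ with $Z=(t/\hbar,y/\hbar,\zeta/\hbar^2)$. The form becomes $\hbar^{n+3}\ip{\Op(p)f}{f}$, where the quantization is in the variable~$Z$ and
\[
p(z,\xi)=\int|T|^j\alpha(z,a,E,T)\,e^{iT(\xi_1+a\cdot\xi'+E\xi_n)}\,dT\,da\,dE,\qquad \alpha=A_he^{-\Theta/h}.
\]
As functions of $(a,E,T)$, the amplitude $\alpha$ and its $z$-derivatives are bounded in the Schwartz space, and $\alpha$ converges there as $(z,h)\to0$.

The symbol~$p$ is the Fourier transform of
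\[
k(Y)=|Y_1|^{j+1-n}\alpha(z,Y'/Y_1,Y_n/Y_1,Y_1).
\]
The rapid decay of~$\alpha$ gives $|\partial^\beta k|\leq C_{\beta m}|Y|^{j+1-n-|\beta|}\langle Y\rangle^{-m}$ for all $\beta$ and~$m$. By a dyadic decomposition $p$ is a symbol of order $-1-j$ in~$\xi$, with seminorms controlled by those of~$\alpha$. Thus $p$ and its $z$-derivatives are bounded in~$S^{-1-j}$, and $p$ converges in~$S^{-1-j}$ to a limit~$p^0(\xi)$ as $(z,h)\to0$.

\emph{Step 2: The limit symbols.} Let $\zeta''=-2\kappa(a)$ at~$z_0$ on the geodesic $\ell(0,a,0)$. At $z=0$ we have, up to cubic terms in $(e,\rho)$, that $\Phi=(e+\kappa\rho)^2/4\kappa$ and $\zeta(\tilde z)=e\rho$. Hence $\Theta/h\to E^2/4\kappa+\kappa T^2/4$. At $z=0$ and $e=\rho=0$ we also have $d\tau/dt=\langle a\rangle=(1+|a|^2)^{1/2}$, and the leading term of~\eqref{eq:weight} gives $b_0\J=(4\pi\kappa)^{-1/2}$. Put
\[
\omega=\xi_1+a\cdot\xi',\qquad\mu=\kappa(a)\big(\tfrac14+\xi_n^2\big).
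\]
Integrating in~$E$, we find that the limit symbols of $\hbar N$ and~$P_\lambda$ are
\begin{align*}
p^0_N(\xi)&=\int\chi(a)\langle a\rangle\sqrt{\pi/\mu}\;e^{-\omega^2/4\mu}\,da>0,\\
p^0_\lambda(\xi)&=-\frac12\int\lambda(a)\langle a\rangle^2\int|T|\,e^{-\mu T^2+iT\omega}\,dT\,da .
\end{align*}

\emph{Step 3: Ellipticity.} We claim that for a large constant~$C_2$
\begin{equation}\label{eq:elliptic}
p^0_\lambda+C_2(p^0_N)^2\geq c\langle\xi\rangle^{-2}.
\end{equation}
Otherwise there is a sequence of covectors along which $\langle\xi\rangle p^0_N\to0$ and $\limsup\langle\xi\rangle^2p^0_\lambda\leq0$. Since $p_N^0$ is positive and continuous, $|\xi|\to\infty$. We may assume that $\xi/|\xi|\to\hat\xi$, and we write $\hat\omega(a)=\hat\xi_1+a\cdot\hat\xi'$.

If $\hat\xi_n\neq0$, then $\mu$ is comparable to~$|\xi|^2$ and $p_N^0\geq c/|\xi|$. So $\hat\xi_n=0$. Suppose that $\hat\omega$ vanishes at a point of~$\spt\chi_0$. Then $\hat\xi'\neq0$, and the set where $\chi\geq c$ and $|\omega|\leq\langle\xi_n\rangle$ has measure at least $c\langle\xi_n\rangle/|\xi|$. This again gives $p_N^0\geq c/|\xi|$. So $\hat\omega$ has no zero on~$\spt\chi_0$, and $\mu/\omega^2\to0$ there.

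The Fourier transform of $-|T|/2$ is $\omega^{-2}$ away from the origin. Therefore
\[
|\xi|^2p^0_\lambda\to\int\lambda\,\frac{\langle a\rangle^2}{\hat\omega^2}\,da=\int\chi_0\,\Delta_a\frac{\langle a\rangle^2}{\hat\omega^2}\,da .
\]
With $\varrho=|\hat\xi'|/|\hat\omega|$ and $|a|\leq1/2$ we have
\[
\Delta_a\frac{\langle a\rangle^2}{\hat\omega^2}=\frac{2(n-2)}{\hat\omega^2}-\frac{8\,a\cdot\hat\xi'}{\hat\omega^3}+\frac{6\langle a\rangle^2|\hat\xi'|^2}{\hat\omega^4}\geq\frac{2-4\varrho+6\varrho^2}{\hat\omega^2}>0 .
\]
The limit is positive. This contradiction proves~\eqref{eq:elliptic}.

\emph{Step 4: Freezing the coefficients.} Let $\eta>0$. Take a cutoff $\beta_1(z)$ with small support which equals~$1$ on a neighborhood~$U_1$ of~$z_0$. Each derivative in~$Z$ of a function of~$z$ gains a factor~$\hbar$. So if the support and then $h$ are small enough, the operators $\beta_1(\Op(p)-p^0(D))$ and $[p^0(D),\beta_1]$ have norm at most~$\eta$ from $H^{-1}$ to~$H^j$. For $F$ supported in~$U_1$ this gives
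\[
\|\beta_1\Op(p)f-p^0(D)f\|_{H^j}\leq2\eta\|f\|_{H^{-1}} .
\]
Let $p_N$ be the symbol of~$\hbar N$. This form is symmetric and nonnegative, and $\Op(p_N)$ is uniformly bounded on~$L^2$. The Cauchy--Schwarz inequality for the form, applied to $f$ and $\beta_1^2\Op(p_N)f$, gives
\[
\|\beta_1\Op(p_N)f\|_{L^2}^2\leq C\hbar^{-n-2}N(F)
\]
with $C$ independent of~$\eta$. Now~\eqref{eq:elliptic} yields
\[
c\|f\|_{H^{-1}}^2\leq\hbar^{-n-3}\big(P_\lambda(F)+C\hbar N(F)\big)+C\eta\|f\|_{H^{-1}}^2 .
\]
We absorb the last term and use $P_\chi(F)\leq C\hbar^{n+3}\|f\|_{H^{-1}}^2$.
\end{proof}

\subsection{The local estimate}\label{sec:local}

Assume that $z_0$ is not the initial point of~$\gamma$. It is then either an interior point, in which case we take $U_0$ in the interior, or the final point of~$\gamma$.

\begin{lemma}\label{lem:local}
Let $\F$ be a uniform family. There are geodesic balls $U'\Subset U\subset U_0$ centered at~$z_0$ such that for all $q\in\F$ and all small~$h$
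\[
\int_{U'\cap M}q^2e^{-\zeta/h}dz\leq Ce^{-c/h}\int_{U\cap M}|q|e^{-\zeta/h}dz+C\int W_\chi\,m\,d\ell,
\]
where for $\ell=(x,x')$
\[
m(\ell)=\sup_{\ell\cap(U\setminus U')}(|u|+|w|)+|u(x')|+|w^T(x')| .
\]
\end{lemma}

\begin{proof}
Let $U'$ and $U\subset U_1$ have radii $l/4$ and~$l/2$, where $l$ is chosen below. Take $\beta\in C_c^\infty(U)$ with $0\leq\beta\leq1$ and $\beta=1$ on~$U'$. Extend $q$ and~$w$ by zero outside~$M$, and put $v=\beta w$ and $F=\frac12\beta\nabla q$, with the distributional gradient. On each geodesic write $v'=F+G$. We claim that
\begin{equation}\label{eq:G}
\|G\|_1\leq L_1\|v\|_{L^1}+Cm(\ell)
\end{equation}
with $L_1$ independent of~$l$.

Inside~$M$ we have $|G|\leq L|v|+|X\beta||w|$ by~\eqref{eq:transport}. If $\beta(x')\neq0$, then $G$ also has an atom at~$x'$, of size $\beta|w-q\nu/(2\ip X\nu)|$. By~\eqref{eq:bdry} this is at most $C(|w^T|+\beta|w|^2)$, with a constant independent of~$l$. Integrating the derivative of $\beta|w|^2$ along~$\ell$ gives $\beta|w|^2(x')\leq2L\|v\|_{L^1}+Cm$. This proves~\eqref{eq:G}.

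Put $\eta=1/(12(1+C_0))$ and choose $l$ with $lL_1\leq\eta$. Since $m$ is bounded, lemma~\ref{lem:line} gives
\[
\big|\mathcal P(F)-\|v\|^2\big|\leq3\eta\|v\|^2+Cm,\qquad|IF|^2\leq C\|v\|^2+Cm .
\]
Lemma~\ref{lem:pos} applies to each component of~$F$. If $z_0\in\partial M$, we see this by extending $q$ smoothly and replacing the indicator function of~$M$ by smooth approximations. The geodesics in $\spt\vartheta$ are uniformly transversal to~$\partial M$, so the three forms converge by dominated convergence.

Write $\mathcal E=\int W_\chi\|v\|^2d\ell$ and $\mathcal R=\int W_\chi m\,d\ell$. Using $|W_\lambda|\leq W_\chi$ we obtain
\[
\mathcal E\leq C_0\int W_\lambda\|v\|^2d\ell+\big(3\eta(1+C_0)+Ch^{1/2}\big)\mathcal E+C\mathcal R .
\]
For small~$h$ the middle term can be absorbed. We now use the nonlinear equation~\eqref{eq:eik}. After an integration by parts it gives
\[
\|v\|^2=\int_\ell\beta^2(q-2Xu)=I(\beta^2q)+O(m).
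\]
The first inequality in~\eqref{eq:annihilate} therefore bounds $\mathcal E$ by the right-hand side of the claim. Finally $|q|\leq L|w|$ gives $I(\beta^2q^2)\leq L^2\|v\|^2$, so the second inequality in~\eqref{eq:annihilate} bounds the left-hand side by~$C\mathcal E$.
\end{proof}

\subsection{Proofs of the global estimates}

Let $\F$ be a uniform family and let $\Omega\subset\G$ be open and connected. We call a point of~$M$ \emph{stable} if it has a neighborhood~$B$ in~$M$ such that $\|q\|_{C^1(B)}\leq C\eps_\Omega(q)^\theta$ for some $C,\theta>0$ and all $q\in\F$.

\begin{lemma}\label{lem:propagate}
If one geodesic in~$\Omega$ consists of stable points, then every geodesic in~$\Omega$ does.
\end{lemma}

\begin{proof}
Write $\eps=\eps_\Omega(q)$. It suffices to consider small~$\eps$. The set~$K$ of points that are not stable is compact. If the claim fails, lemma~\ref{lem:touch} gives $\gamma$, $z_0\in K$ and~$\zeta$. Reversing the orientation of all geodesics if necessary, we may assume that $z_0$ is not the initial point~$x_0$ of~$\gamma$. Then $x_0$ is stable.

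Take $U_0$ so small that $\zeta>0$ on $K\cap\overline{U_0}\setminus\{z_0\}$. Take $\spt\vartheta\subset\Omega$ so small that its geodesics start close to~$x_0$ and meet~$K$ only in~$U_0$. Let $U'$, $U$ and~$c$ be given by lemma~\ref{lem:local}, and choose $0<\delta<c/2$ with $K\cap\overline{U_0}\cap\{\zeta\leq\delta\}\subset U'$. The two compact sets
\[
\overline U\cap M\cap\{\zeta\leq-\delta\}\qquad\text{and}\qquad\bigcup_{\ell\in\spt\vartheta,\ \Phi(\ell)\leq\delta}\ell\setminus U'
\]
consist of stable points. On them $|q|+|\nabla q|\leq C\eps^{\theta_1}$ for some $\theta_1>0$, which we allow to decrease from line to line.

We show that $m(\ell)\leq C\eps^{\theta_1}$ if $\ell=(x,x')\in\spt\vartheta$ and $\Phi(\ell)\leq\delta$. The terms at~$x'$ are $O(\eps^{1/2})$. Since $U'$ is convex, every point of $\ell\setminus U'$ is joined to $x$ or to~$x'$ by an arc of $\ell\setminus U'$. On such an arc, away from~$x$, equations \eqref{eq:eik} and~\eqref{eq:transport} and Gr\"onwall's inequality bound $|u|+|w|$ by a constant times its value at one point plus $C\eps^{\theta_1}$. If $x'\notin U'$, the value at~$x'$ is $O(\eps^{\theta_1})$ by~\eqref{eq:bdry}. In a fixed neighborhood of the stable point~$x_0$, comparing the lengths of curves in the two metrics gives $|u|\leq C\eps^{\theta_1}$. Interpolation then bounds $w$ at a small fixed distance from~$x$. This proves the estimate for~$m$.

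For the geodesics with $\Phi>\delta$ we use that $m$ is bounded and $W_\chi\leq Ch^{-1/2}e^{-\delta/h}$. We split the integral over $U\cap M$ in lemma~\ref{lem:local} at $\zeta=-\delta$ and obtain
\[
\int_{U'\cap M}q^2e^{-\zeta/h}dz\leq Ch^{-1/2}\big(e^{-\delta/h}+\eps^{\theta_1}e^{C/h}\big).
\]
Hence
\[
\int_{U'\cap M\cap\{\zeta<\delta/2\}}q^2\,dz\leq C\big(e^{-\delta/4h}+\eps^{\theta_1}e^{C/h}\big).
\]
Choose $1/h$ to be a small multiple of $\log(1/\eps)$, or let $h\to0$ if $\eps=0$. The right-hand side is then bounded by a constant times a positive power of~$\eps$. By interpolation $z_0$ is stable, which is a contradiction.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:main}]
We may assume that $\Gamma$ is a small ball around a point~$x_0$. The geodesics starting in~$\Gamma$ then form a connected open set~$\Omega$. They cover~$M$ and include arbitrarily short geodesics near~$x_0$. By lemma~\ref{lem:propagate} and compactness, a H\"older estimate holds in all of~$M$ for any uniform family for which $x_0$ is stable.

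By lemma~\ref{lem:SUV} this applies to two kinds of families. The first is a single simple metric with $\eps_\Gamma(q)=0$, and we conclude that $q=0$. The second is $\F_0=\{q:\|q\|_{C^k}\leq\eta\}$ for suitable $k$ and~$\eta$, and we obtain the estimate on~$\F_0$ with an exponent~$\theta$. If $\F$ is an a priori class, then $\eps_\Gamma$ is continuous on~$\F$ and can vanish only at~$0$. It is therefore bounded below on $\F\setminus\F_0$, and the estimate extends to~$\F$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:general}]
For functions supported in~$K_0$ all points outside~$K_0$ are stable. The geodesic missing~$K_0$ thus satisfies the hypothesis of lemma~\ref{lem:propagate}, and all points of~$M$ are stable for every uniform family. We conclude as in the previous proof.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor:V}]
Choose a small ball $V'\subset V$ in the interior of~$M$ which meets the geodesic that misses~$K_0$. The geodesics meeting~$V'$ form a connected open set and cover~$M$, so theorem~\ref{thm:general} applies.
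\end{proof}

\subsection{The Euclidean case}

Here there is a single weight that annihilates the X-ray transform exactly.

\begin{proof}[Proof of theorem~\ref{thm:euclid}]
Write $\eps=\eps_\Gamma(q)$, and let $\eta>0$ be a small number to be fixed later. By theorem~\ref{thm:main} and the compactness of~$\F$ we may assume that $q$ is so small that $\|u\|_{C^2(M)}\leq\eta$ for all sources~$x$. Note that $u$ vanishes in a ball of fixed radius around~$x$.

Choose coordinates $z=(y,z_n)$ with $0\in\Gamma$ and $M\subset\{z_n\geq0\}$. Let $K_1$ be a compact neighborhood of~$K_0$ in the interior of~$M$. Parametrize lines by $y=a+z_nb$, put $d\ell=da\,db$, and identify $a$ with the point $(a,0)$. Take $\chi_0,\chi$ as before, now functions of $a\in\R^{n-1}$ supported close to~$0$, but with
\[
\lambda=\partial_1^m\chi_0+\kappa\,\partial_1^2\chi_0,\qquad W_\lambda=\lambda(a)\langle b\rangle^{-1}\vartheta(b).
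\]
Here $\vartheta\geq0$ is a cutoff which equals~$1$ on the slopes of all lines from a neighborhood of $\spt\chi$ to~$K_1$. The even integer~$m$ and $\kappa>0$ are chosen below, and $W_\chi$ is defined like~$W_\lambda$. All lines in $\spt W_\chi$ enter~$M$ through~$\Gamma$. A change of variables gives
\begin{equation}\label{eq:exact}
\int W_\lambda\,Iq\,d\ell=\int\lambda\,da\int q\,z_n^{1-n}dz=0 .
\end{equation}

Let $r=|z-x|$ and $v=rw$. Multiplying~\eqref{eq:eik} by~$r$ and taking the gradient gives
\[
\partial_rv=\tfrac12\nabla(rq)-\tfrac12\nabla(r|w|^2).
\]
Extend $v$ by zero beyond~$x'$, where $|w|\leq C\eps^{1/2}$ by~\eqref{eq:bdry}. We apply lemma~\ref{lem:line} in the variable $-1/r$, in which $\|v\|^2=\int_\ell|w|^2dr$. With $F=\frac12\nabla(rq)\,dr$ we have $\|G\|_1\leq C\eta\|v\|+C\eps^{1/2}$. Together with~\eqref{eq:basic} this gives
\begin{equation}\label{eq:rays}
\big|\mathcal P(F)-\|v\|^2\big|+\Big|\int dF\Big|^2+|Iq|^2\leq C\eta\|v\|^2+C_\eta\eps .
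\end{equation}

Consider the quadratic forms
\[
Q_\lambda(q)=\int W_\lambda\,\mathcal P(F)\,d\ell,\qquad N(q)=\int W_\chi\Big(\Big|\int dF\Big|^2+|Iq|^2\Big)d\ell,
\]
and define $Q_\chi$ like~$Q_\lambda$. On each line
\[
\mathcal P(F)=-\frac18\iint|r-r'|\,\Big(\nabla q+\frac{qX}{r}\Big)(r)\cdot\Big(\nabla q+\frac{qX}{r}\Big)(r')\,dr\,dr' .
\]
Writing the kernels in polar coordinates, we see that over~$K_1$ the forms $Q_\lambda$ and~$Q_\chi$ are given by classical pseudodifferential operators of order~$0$, and $N$ by one of order~$1$. The principal symbol $\sigma_N$ of~$N$ is nonnegative, and it is positive at $(z,\xi)$ if $\xi\cdot(z-a)=0$ for some $a\in\spt\chi_0$. At all other covectors the principal symbol of~$Q_\lambda$ is
\[
\sigma_Q=\tfrac14|\xi|^2z_n^{1-n}\int\chi_0\,(\partial_1^m+\kappa\partial_1^2)H\,da,\qquad H(a)=\frac{|z-a|^2}{(\xi\cdot(z-a))^2}.
\]
Put $R=|z-a|$, $\omega=\xi\cdot(z-a)$ and $\varrho=\xi_1/\omega$. Expanding $H$ in the first variable gives, for $j\geq2$,
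\[
\frac{\partial_1^jH}{j!}=\frac{\varrho^{j-2}}{\omega^2}\big((j+1)R^2\varrho^2-2j(y_1-a_1)\varrho+j-1\big).
\]
The quadratic polynomial in parentheses is positive definite if $jz_n>R$. Choose an even $m>2$ with $mz_n>2R$ for all $z\in K_1$ and all $a$ near~$0$. For small $|\varrho|$ we then have $\partial_1^mH\geq0$ and $\partial_1^2H>0$. For the remaining~$\varrho$ we have $\partial_1^mH\geq c|\partial_1^2H|$ and $\partial_1^mH>0$. So for small~$\kappa$ we get $\sigma_Q>0$ wherever $\sigma_N=0$.

By compactness $\sigma_Q+C\sigma_N^2/|\xi|^2>0$ over~$K_1$ for large~$C$. The Cauchy--Schwarz inequality bounds the square of the local $H^{-1/2}$ norm of the operator of~$N$ applied to~$q$ by $CN(q)$. G\aa rding's inequality therefore gives, for $q$ supported in~$K_0$,
\[
c\|q\|_{L^2}^2\leq Q_\lambda(q)+CN(q)+C\|q\|_{H^{-1}}^2 .
\]
For every $\delta>0$ we have $\|q\|_{H^{-1}}^2\leq\delta\|q\|_{L^2}^2+C_\delta N(q)$. Otherwise Rellich's theorem would give a nonzero $L^2$ function supported in~$K_0$ whose integrals vanish on all lines meeting a small ball disjoint from~$K_0$. This is impossible, because a compactly supported distribution that vanishes in an open set and integrates to zero over all lines meeting that set is zero \cite[Theorem 1.2]{IM1}. Thus
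\[
Q_\chi(q)\leq C\|q\|_{L^2}^2\leq C_0Q_\lambda(q)+C_1N(q).
\]
Put $\mathcal E=\int W_\chi\|v\|^2d\ell$. By \eqref{eq:rays}, \eqref{eq:basic} and~\eqref{eq:exact},
\[
\mathcal E\leq C_0\int W_\lambda\big(Iq-2u(x')\big)\,d\ell+C\eta\,\mathcal E+C_\eta\eps\leq C\eta\,\mathcal E+C_\eta\eps .
\]
Fixing $\eta$ small gives $\mathcal E\leq C\eps$. Finally $|q|\leq C|w|$ gives $\|q\|_{L^2}^2\leq C\mathcal E$.
\end{proof}

\subsection{Optimality}

\begin{proof}[Proof of theorem~\ref{thm:sharp}]
Let $\psi\in C^\infty(M)$ have the given covector as its differential at the given point. Take a cutoff $\beta\not\equiv0$ supported so close to this point that $X\psi\neq0$ on $\spt\beta$ for all sources $x\in\overline\Gamma$. For a fixed integer $m\geq3$ and $k\to\infty$ put
\[
q_\pm=\pm k^{-m}\beta\cos(k\psi).
\]
Then $\|q_\pm\|_{L^2}^2=k^{-2m}(\frac12\|\beta\|_{L^2}^2+o(1))$, and $Iq_\pm=O(k^{-\infty})$ on geodesics from~$\Gamma$ by nonstationary phase. We claim that on $\Gamma\times\partial M$
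\begin{equation}\label{eq:wkb}
d_{q_+}-d_{q_-}=O(k^{-\infty}),\qquad|d_{q_+}-d_0|\leq Ck^{-2m}+O(k^{-2m-1}),
\end{equation}
with $C$ independent of~$m$.

We work in a slightly larger simple manifold, which does not change the distances in~$M$ when $k$ is large. We look for a formal solution of $|\nabla\phi|^2=1+q_+$ of the form
\[
\phi=d_0(x,\cdot)+\sum_{j>m}k^{-j}u_j(z,k\psi(z)),
\]
where $u_j(z,\varphi)$ is $2\pi$-periodic in~$\varphi$ and vanishes near~$x$. Put $u_m=0$ and $Y_i=\nabla_zu_i+\partial_\varphi u_{i+1}\nabla\psi$ for $i\geq m$. The equations are
\[
2(X\psi)\,\partial_\varphi u_{j+1}+2Xu_j=\delta_{jm}\beta\cos\varphi-\sum_{i+i'=j}\ip{Y_i}{Y_{i'}},\qquad j\geq m .
\]
The mean value in~$\varphi$ is a transport equation for the mean of~$u_j$. The rest determines the oscillating part of~$u_{j+1}$, which by induction is supported in~$\spt\beta$. The means vanish for $j<2m$, and the mean of~$u_{2m}$ does not depend on~$m$. Replacing $\varphi$ by $\varphi+\pi$ gives the formal solution for~$q_-$, and the two agree on~$\partial M$.

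A sufficiently long truncation~$\phi$ satisfies the eikonal equation up to $O(k^{-j})$ for any given~$j$. Integrating $d\phi$ along a shortest path gives $\phi\leq d_{q_\pm}(x,\cdot)+O(k^{-j})$. The backward gradient line of~$\phi$ from any point of~$M$ stays close to a geodesic of~$g_0$ and ends at~$x$. Integrating along it gives the opposite inequality. This proves~\eqref{eq:wkb}.

For part~(a) we take $q_j=q_+$ with $m=j+3$ and $k$ large enough, depending on~$j$.

For part~(b) let $\mathcal U$ be the open set of those $f\in C^\infty(M)$ for which $e^fg_0$ is simple and satisfies the hypothesis of the theorem. Let $\mathcal U_j\subset\mathcal U$ consist of those~$f$ for which some $q$ satisfies $\|q\|_{C^j}<1/j$ and $\eps_\Gamma(q)<\|q\|_{L^2}^j$, with $e^fg_0$ as the reference metric. This set is open because distances depend continuously on the metric. To see that it is dense, apply~\eqref{eq:wkb} to any $e^fg_0$ with $f\in\mathcal U$. If $m$ and then $k$ are large, the reference metric $(1+q_+)e^fg_0$ is as close to $e^fg_0$ as we wish, and $q=(1+q_-)/(1+q_+)-1$ has the required properties. Hence $\bigcap_j\mathcal U_j$ is residual in~$\mathcal U$.
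\end{proof}

\end{document}
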